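\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Simple type and universal corks for diffeomorphisms]{Simple type and universal corks\\ for diffeomorphisms of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K41, 57R50, 57R52}
\keywords{Seiberg--Witten invariant; simple type; exotic diffeomorphism; cork}

\begin{abstract}
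A homologically trivial diffeomorphism of $2\CP\#n\CPb$ has a Seiberg--Witten invariant for each spin$^c$ structure. We show that these invariants do not have simple type: every characteristic class of negative square, for which the parametrized moduli space has non-negative dimension, has invariant $\pm1$ on some diffeomorphism. We deduce that there is no universal cork for exotic diffeomorphisms, even if one allows finitely many corks and arbitrary compositions.
\end{abstract}

\maketitle

\section{Introduction}

The Seiberg--Witten invariants were introduced for closed four-manifolds \cite{Witten}, and were later carried over to diffeomorphisms and to more general families \cite{Rub98,Rub01,LL}. In each setting, one integrates a power of the point class $U$ over a moduli space. For a single manifold with $b^+>1$, the simple type conjecture says that only zero-dimensional moduli spaces contribute; a proof has recently appeared in \cite{ST}. For diffeomorphisms, the invariants are used to detect \emph{exotic} ones, which are isotopic to the identity topologically but not smoothly.

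Exotic diffeomorphisms are often local. Krushkal, Mukherjee, Powell and Warren \cite{KMPW} proved that a diffeomorphism of a simply connected four-manifold, which becomes isotopic to the identity after one connected sum with $S^2\times S^2$, can be isotoped to be supported in a compact contractible submanifold. Such a submanifold is called a \emph{cork} for the diffeomorphism. This raises the question of whether there is a \emph{universal cork}: one compact contractible manifold which, suitably embedded, is a cork for every diffeomorphism that has a cork at all. Konno and Mallick \cite{KoMa} ruled out contractible manifolds with Seifert fibered boundary. They also showed that there is no compact manifold which always carries, through a single embedding, all the exotic diffeomorphisms at once. We will answer the question with no condition on the boundary, and with the embedding allowed to depend on the diffeomorphism.

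Our examples live on the manifolds $X_n=2\CP\#n\CPb$. Let $\mc{T}_n$ be the group of smooth isotopy classes of diffeomorphisms of $X_n$ that act trivially on homology; each non-trivial element of $\mc{T}_n$ is exotic \cite{Perron,Quinn,GGHKP}. Since $b^+(X_n)=2$, the invariant of a diffeomorphism depends on a chamber. Elements of $\mc{T}_n$ have a preferred chamber, the constant chamber of \cite{BT}, and we will always use that one. A characteristic class $c$ with
\begin{equation}\label{eq:k}
c^2=10-n+8k,\qquad k\geq0,
\end{equation}
then gives a homomorphism $\SW(\cdot,c)\colon\mc{T}_n\to\Z$, obtained by integrating $U^k$ over a moduli space of dimension $2k$. Simple type would say that this homomorphism is zero for $k>0$. Our first theorem shows that it fails as soon as $n\geq19$, and in arbitrarily large dimensions.

\begin{thm}\label{thm:main}
Let $c\in H^2(X_n;\Z)$ be any characteristic class with $10-n\leq c^2<0$. Then there is a diffeomorphism $f$ of $X_n$, supported in a compact contractible submanifold, with $\SW(f,c)=\pm1$.
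\end{thm}

The boundary of a cork bounds the dimensions in which the invariant can be non-zero, and this leads to the second theorem.

\begin{thm}\label{thm:cork}
Let $\mc{Y}$ be a finite set of rational homology three-spheres. Let $\mc{N}_n\subset\mc{T}_n$ be the normal subgroup generated by all diffeomorphisms supported in smoothly embedded rational homology balls whose boundary is diffeomorphic to a member of $\mc{Y}$. Then for all sufficiently large $n$, there is an exotic diffeomorphism of $X_n$ which has a cork but does not lie in $\mc{N}_n$, and $\mc{T}_n/\mc{N}_n$ surjects onto a free abelian group of infinite rank. In particular, there is no universal cork for exotic diffeomorphisms.
\end{thm}

The strategy of blowing up until wall crossing occurs in large dimension, and then bounding that dimension by stretching a neck, is due to Morgan and Szab\'o \cite{MS}, who used it for $h$-cobordisms between manifolds with $b^+=1$; see \cite{Auckly,Ladu} for related work on surfaces and on protocorks. Products of reflections in spheres were first used to build exotic diffeomorphisms by Ruberman \cite{Rub98}, and the first examples with $b^+=2$ are those of Baraglia and Tomlin \cite{BT}. Our argument relies on $b^+=2$, and we make no claim about simple type for diffeomorphisms when $b^+>2$.

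In Section~\ref{sec:basics}, we will fix notation for the Seiberg--Witten equations; in Section~\ref{sec:mcg}, we will define the homomorphisms $\SW(\cdot,c)$; in Section~\ref{sec:reflections}, we will construct the diffeomorphisms and prove Theorem~\ref{thm:main}; in Section~\ref{sec:necks}, we will prove a vanishing theorem for diffeomorphisms supported in rational homology balls; and in Section~\ref{sec:corks}, we will put the two together to prove Theorem~\ref{thm:cork}.

\section{Seiberg--Witten basics}\label{sec:basics}

Write $X=X_n$ and $L=H^2(X;\Z)$, which we identify with $H_2(X;\Z)$. Diffeomorphisms preserve orientation, and they act on metrics, forms and cohomology by pushing forward. Since $X$ is simply connected, spin$^c$ structures correspond to characteristic classes $c\in L$. Such a class has $c^2\equiv2-n\pmod 8$. If it satisfies \eqref{eq:k}, then its Dirac operator has complex index $k+1$, and its moduli space has expected dimension $2k-1$.

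Let $\Gr$ be the space of positive definite two-planes in $L\otimes\R$; it is contractible. For $P\in\Gr$, let $c^P$ be the orthogonal projection of $c$ to $P$. Let
\[
\mc{P}=\{v\in L\otimes\R\mid v^2>0\}.
\]
For each $P\in\Gr$, the space $\mc{P}$ deformation retracts onto $P\setminus\{0\}$ by orthogonal projection. We fix an orientation of the positive planes. This orients the moduli spaces, and it assigns a \emph{degree} to each loop in $\mc{P}$. A metric $g$ determines the plane $P(g)\in\Gr$ of self-dual harmonic forms.

For a spin$^c$ connection $A$, let $F_A$ be the curvature of the determinant line, normalized to be a real form representing $c$. Given a metric $g$ and a self-dual form $\eta$, the equations are
\[
D_A\Phi=0,\qquad F_A^+=q(\Phi)+\eta,
\]
where $q$ is the usual quadratic map, normalized accordingly. Let $[\eta]\in P(g)$ be the harmonic part of $\eta$, and put
\[
w(g,\eta)=c^{P(g)}-[\eta].
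\]
Reducible solutions exist precisely when $w(g,\eta)=0$. Otherwise $w(g,\eta)\in\mc{P}$.

\begin{lem}\label{lem:finite}
Fix an integer $m$, a compact family of metrics, and a compact set $\mc{K}\subset\Gr$. For all but finitely many characteristic classes $c$ with $c^2=m$, the equations with $\eta=0$ have no solution, reducible or not, for any metric in the family, and $c^P\neq0$ for all $P\in\mc{K}$.
\end{lem}

\begin{proof}
Each $P\in\Gr$ defines a Euclidean norm by $|c|_P^2=2(c^P)^2-c^2$, and these norms are uniformly equivalent on compact subsets of $\Gr$. If there is a solution for the metric $g$, the Weitzenb\"ock formula bounds $\|F_A^+\|_{L^2}$, and hence $(c^{P(g)})^2$, in terms of the scalar curvature. If instead $c^P=0$ for some $P\in\mc{K}$, then $|c|_P^2=-m$. In either case $c$ lies in a bounded subset of $L$.
\end{proof}

\section{Invariants of mapping classes}\label{sec:mcg}

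Let $f$ act trivially on $L$, and let $c$ satisfy \eqref{eq:k}. The spin$^c$ structure extends to the vertical tangent bundle of the mapping torus of $f$, uniquely up to isomorphism. Let $\gamma=(g_t,\eta_t)$ be a path with $(g_1,\eta_1)=f_*(g_0,\eta_0)$ and with $w(g_t,\eta_t)\neq0$ for all $t$. After reparametrizing, it defines a smooth family of equations on the mapping torus. Since $f$ acts trivially on $L$, the path $w(g_t,\eta_t)$ is a loop in $\mc{P}$; call its degree $\deg_c(\gamma)$.

After a small generic change of $\eta_t$, the parametrized moduli space $\mc{M}$ is a closed oriented manifold of dimension $2k$. The solutions in Coulomb gauge form a circle bundle over $\mc{M}$, whose fibers are the orbits of the constant gauge transformations. This bundle defines the class $U\in H^2(\mc{M};\Z)$. Put
\[
\sw(f,c,\gamma)=\langle U^k,[\mc{M}]\rangle.
\]
We will use the family wall crossing formula, in the case where the base is a circle, $b_1=0$ and $b^+=2$.

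\begin{thm}[\cite{LL}; see also \cite{BK}]\label{thm:wall}
For fixed $f$ and $c$, the number $\sw(f,c,\gamma)$ depends only on $\deg_c(\gamma)$, and
\[
\sw(f,c,\gamma)-\sw(f,c,\gamma')=\pm\bigl(\deg_c(\gamma)-\deg_c(\gamma')\bigr).
\]
\end{thm}

The coefficient is $\pm1$ for every $k$ because the link of a reducible solution is $\mathbb{CP}^k$, on which $U^k$ evaluates to $\pm1$. Define $\SW(f,c)=\sw(f,c,\gamma)$, where $\gamma$ is any path with $\deg_c(\gamma)=0$. The following is standard, cf.\ \cite{Rub01,BT}.

\begin{lem}\label{lem:hom}
The map $\SW(\cdot,c)$ is a homomorphism from $\mc{T}_n$ to $\Z$.
\end{lem}

\begin{proof}
Fix $u\in\mc{P}$. On any bundle with fiber $X$ and homologically trivial monodromy, choose fiberwise metrics $g$, and choose perturbations so that $w(g,\eta)=u^{P(g)}$. This vector is never zero. Along any loop in the base it has degree zero, since it factors through the contractible space $\Gr$. Both properties survive a small generic change of $\eta$.

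Isotopic diffeomorphisms have isomorphic mapping tori, so $\SW(\cdot,c)$ is well defined on $\mc{T}_n$. Given $f_1$ and $f_2$, apply the construction to the bundle over a pair of pants whose boundary consists of the mapping tori of $f_1$, $f_2$ and $f_1f_2$. The spin$^c$ structure extends over this bundle, because the base retracts to a graph. The parametrized moduli space is then a compact oriented cobordism over which $U$ extends, and so $\SW(f_1f_2,c)=\SW(f_1,c)+\SW(f_2,c)$.
\end{proof}

All our calculations will be made along paths where the equations have no solutions.

\begin{lem}\label{lem:empty}
Let $g_t$ be a path of metrics with $g_1=f_*g_0$. Suppose that the equations for $c$ with $\eta=0$ have no solution for any $g_t$. Then, up to sign, $\SW(f,c)$ is the degree of the loop $t\mapsto c^{P(g_t)}$.
\end{lem}

\begin{proof}
The path $\gamma=(g_t,0)$ has no reducible solutions, and $\sw(f,c,\gamma)=0$. Now apply Theorem~\ref{thm:wall}.
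\end{proof}

\begin{lem}\label{lem:support}
For fixed $f$ and $k$, only finitely many classes $c$ satisfying \eqref{eq:k} have $\SW(f,c)\neq0$.
\end{lem}

\begin{proof}
Choose a path of metrics from $g_0$ to $f_*g_0$, and let $\mc{K}\subset\Gr$ be the image of a null-homotopy of the loop $P(g_t)$. By Lemma~\ref{lem:finite}, for all but finitely many $c$, the hypothesis of Lemma~\ref{lem:empty} holds and the loop $c^{P(g_t)}$ extends to a disk in $\mc{P}$.
\end{proof}

\section{A pair of reflections}\label{sec:reflections}

Fix a characteristic class $c$ with $10-n\leq c^2<0$; in particular $n\geq11$. The manifold $X$ is diffeomorphic to $M\#(S^2\times S^2)$, where $M=\CP\#(n-1)\CPb$. Since $M$ is simply connected and indefinite, a theorem of Wall \cite{Wall} says that every isometry of $L$ is induced by a diffeomorphism of $X$.

\begin{lem}\label{lem:sphere}
There is a smoothly embedded sphere $S\subset X$ with simply connected complement, whose class $s$ is not characteristic and satisfies $s^2=2$ and $s\cdot c=0$.
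\end{lem}

\begin{proof}
The lattice $c^\perp\subset L$ is even, has signature $(2,n-1)$, and has cyclic discriminant group. An even indefinite lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary 1.13.5]{Nikulin}. Hence $c^\perp$ contains a hyperbolic plane $H$. The complement of $H$ in $L$ is odd and unimodular of signature $(1,n-1)$, so it is isomorphic to $H_2(M)$. By Wall's theorem, some diffeomorphism carries $H_2(S^2\times S^2)$ to $H$. Let $S$ be the image of the diagonal sphere. It meets a sphere of square zero transversely in a single point, so its complement is simply connected and its class is not characteristic.
\end{proof}

A tubular neighborhood of $S$ is the disk tangent bundle of $S^2$. Let $r$ be the generalized Dehn twist supported in this neighborhood. It reverses $S$, so it induces the reflection
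\[
R(x)=x-(x\cdot s)s
\]
of $L$. Note that $Rc=c$. Choose a rational vector $p$ orthogonal to $s$ and $c$ with $p^2>0$, and let $P_0\in\Gr$ be the plane spanned by $s$ and $p$.

\begin{lem}\label{lem:flat}
There are commuting one-parameter groups $A^x$ and $B^y$ of isometries of $L\otimes\R$ with the following properties.
\begin{enumerate}
\item $A=A^1$ and $B=B^1$ preserve $L$.
\item $A^xp=p$, $B^ys=s$, $RA^x=A^{-x}R$ and $RB^y=B^yR$.
\item The classes $A^iB^jc$, for $(i,j)\in\Z^2$, are distinct.
\item There are non-zero constants $\kappa_1,\kappa_2,\lambda$ with
\[
c\cdot A^xs=\kappa_1\sinh(\lambda x),\qquad c\cdot B^yp=\kappa_2\sinh(\lambda y).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $E\subset L\otimes\Q$ be the orthogonal complement of $s$ and $p$. It is negative definite of dimension $n$, and it contains $c$. By Meyer's theorem, a negative definite rational form of rank at least four represents every negative rational number. Therefore there are orthogonal vectors $e_1,e_2\in E$ with $e_1^2=-2s^2$ and $e_2^2=-2p^2$. Reflecting both in a non-zero vector $v\in E$ replaces $c\cdot e_i$ by
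\[
c\cdot e_i-2(c\cdot v)(e_i\cdot v)/v^2.
\]
This is not identically zero as a function of $v$, since the quadratic form $(c\cdot v)(e_i\cdot v)$ has rank one or two, whereas $v^2$ has rank $n$. Thus we may assume that $c\cdot e_1$ and $c\cdot e_2$ are both non-zero.

Define an isometry $A_0$ by $s\mapsto3s+2e_1$ and $e_1\mapsto4s+3e_1$, and by the identity on the orthogonal complement of $s$ and $e_1$. It lies on a one-parameter group of hyperbolic rotations of this plane, with
\[
A_0^xs=\cosh(\lambda_0x)\,s+\tfrac{1}{\sqrt2}\sinh(\lambda_0x)\,e_1,\qquad\lambda_0=\log(3+2\sqrt2).
\]
Define $B_0^y$ in the same way using $p$ and $e_2$. Both $A_0$ and $B_0$ preserve the lattice $L'$ spanned by $s,e_1,p,e_2$ and a rational basis of their orthogonal complement. For some integer $d>0$, we have $dL'\subset L\subset d^{-1}L'$. There are only finitely many lattices between these two, so $A_0^m$ and $B_0^m$ preserve $L$ for some $m>0$. Put $A^x=A_0^{mx}$ and $B^y=B_0^{my}$.

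Properties (1), (2) and (4) are now immediate. Property (3) holds because the projections of $c$ to the two rotated planes are non-zero multiples of $e_1$ and $e_2$.
\end{proof}

Choose diffeomorphisms $a$ and $b$ inducing $A$ and $B$. For $N>0$, define
\[
v_N=a^Nb^{2N}a^{-N},\qquad f_N=b^{-N}\bigl(v_N\,r\,v_N^{-1}\,r^{-1}\bigr)b^N.
\]
The diffeomorphism $v_N$ induces $B^{2N}$, which commutes with $R$. Therefore $f_N$ acts trivially on $L$.

\begin{lem}\label{lem:value}
For all sufficiently large $N$, $\SW(f_N,c)=\pm1$.
\end{lem}

\begin{proof}
Fix a metric $g$, and for each $z\in\{a,b,r\}$, fix a path of metrics $\gamma_z$ from $g$ to $z_*g$. Define model paths in $\Gr$, for $t\in[0,1]$, by
\[
\bar\gamma_a(t)=A^tP_0,\qquad\bar\gamma_b(t)=B^tP_0,\qquad\bar\gamma_r(t)=P_0.
\]
Since $RP_0=P_0$, each $\bar\gamma_z$ runs from $P_0$ to $z_*P_0$. Fix a path $\delta$ from $P(g)$ to $P_0$. As $\Gr$ is contractible, there are maps $Q_z\colon[0,1]^2\to\Gr$ whose four sides are $P(\gamma_z)$, $\bar\gamma_z$, $\delta$ and $z_*\delta$.

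Apply Lemma~\ref{lem:finite} to the three paths $\gamma_z$ and to the images of the three squares $Q_z$. In view of Lemma~\ref{lem:flat}(3), the following holds for all large $N$.
\begin{itemize}
\item[($*$)] If $\max(|i|,|j|)=N$, then the class $A^{-i}B^{-j}c$ has no solutions with $\eta=0$ along any $\gamma_z$, and it has non-zero projection to every plane in the image of any $Q_z$.
\end{itemize}

Let $\gamma_{z^{-1}}$ be the reverse of the path $z^{-1}_*\gamma_z$. A word $z_1\cdots z_m$ in the letters $a^{\pm1},b^{\pm1},r^{\pm1}$ determines a path from $g$ to $(z_1\cdots z_m)_*g$, namely the concatenation of the paths $(z_1\cdots z_{l-1})_*\gamma_{z_l}$. Take the path for the word
\[
(a^Nb^{2N}a^{-N})\;r\;(a^Nb^{-2N}a^{-N})\;r^{-1},
\]
and push it forward by $b^{-N}$. The result is a path $\gamma$ from $g'=b^{-N}_*g$ to $(f_N)_*g'$. Each segment of $\gamma$ is a path $h_*\gamma_z$ or its reverse, where $z\in\{a,b,r\}$ and $h$ is a diffeomorphism. The isometry induced by $h$ is as follows.
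\begin{itemize}
\item In the first bracket, it is $A^iB^{-N}$, then $A^NB^j$, then $A^iB^N$, where $0\leq i<N$ and $-N\leq j<N$.
\item For the letter $r$, it is $B^N$.
\item In the second bracket, it is $RA^iB^N$, then $RA^NB^j$, then $RA^iB^{-N}$, with the same ranges of $i$ and $j$.
\item For the letter $r^{-1}$, it is $B^{-N}$.
\end{itemize}
Since $Rc=c$, the class $h^{-1}_*c$ is always one of those in ($*$). Solutions for $c$ along $h_*\gamma_z$ correspond to solutions for $h_*^{-1}c$ along $\gamma_z$. Hence there are no solutions for $c$ anywhere along $\gamma$. By Lemma~\ref{lem:empty}, it remains to find the degree of $c^P$ as $P$ runs around the loop $P(\gamma)$.

The squares $h_*Q_z$ fit together to give a homotopy from $P(\gamma)$ to the loop made out of the model paths $h_*\bar\gamma_z$. By ($*$), $c^P\neq0$ throughout this homotopy. Consider the map
\[
\phi\colon\R^2\to\Gr,\qquad\phi(x,y)=A^xB^yP_0.
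\]
We have $R\phi(x,y)=\phi(-x,y)$. The list above therefore shows that the model loop is the image under $\phi$ of the boundary of the square $[-N,N]^2$, traversed once: the first bracket gives the right half, and the second gives the left half.

The plane $\phi(x,y)$ has the orthogonal basis $(A^xs,B^yp)$. This basis is defined on the whole square, so we may use it to compute the degree. In this basis, the projection of $c$ has coordinates
\[
\Bigl(\frac{\kappa_1}{s^2}\sinh(\lambda x),\ \frac{\kappa_2}{p^2}\sinh(\lambda y)\Bigr).
\]
This vector has degree $\pm1$ around the boundary of the square.
\end{proof}

\begin{lem}\label{lem:hascork}
The diffeomorphism $f_N$ is isotopic to one supported in a compact contractible submanifold.
\end{lem}

\begin{proof}
We argue as in \cite{AKMR}. Write
\[
f_N=(h_1rh_1^{-1})(h_2rh_2^{-1})^{-1},\qquad h_1=b^{-N}v_N,\quad h_2=b^{-N}.
\]
The two factors in brackets are the generalized Dehn twists in the spheres $S_i=h_i(S)$. Up to isotopy, such a twist depends only on the isotopy class of the oriented sphere. Indeed, the parametrization of a tubular neighborhood is unique up to isotopy, since $\operatorname{Diff}^+(S^2)$ and the space of maps $S^2\to SO(2)$ are both connected.

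As $Bs=s$, both spheres represent $s$. They have simply connected complements, and $s$ is not characteristic. By the main theorem of \cite{AKMRS}, two such spheres are smoothly isotopic in $X\#(S^2\times S^2)$, where the sum is taken away from them. Hence $f_N$ becomes isotopic to the identity after one stabilization. The theorem of \cite{KMPW} quoted in the introduction now provides the contractible submanifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N$ large enough for Lemma~\ref{lem:value}, and isotope $f_N$ as in Lemma~\ref{lem:hascork}.
\end{proof}

\section{Long necks}\label{sec:necks}

The aim of this section is the following vanishing theorem.

\begin{thm}\label{thm:vanish}
For each oriented rational homology sphere $Y$, there is an integer $m(Y)$ with the following property. Let $W\subset X_n$ be a smooth rational homology ball with boundary $Y$, let $f$ be a diffeomorphism supported in the interior of $W$, and let $c$ satisfy \eqref{eq:k}. If $2k-1>m(Y)$, then $\SW(f,c)=0$.
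\end{thm}

Note that such an $f$ acts trivially on $L$, and that $m(Y)$ does not depend on $n$, $W$ or $f$. We will work with the blown-up configuration spaces of Kronheimer and Mrowka \cite{KM}. We need their transversality and compactness theorems, but no gluing theorem.

\subsection{The critical points}\label{subsec:crit}

Fix a metric on $Y$. For each of its finitely many spin$^c$ structures, fix a small admissible perturbation $\mf{q}$. For each spin$^c$ structure, the critical points in the blow-up consist of finitely many irreducible ones, together with a sequence $\mf{a}_i$, $i\in\Z$, lying over the unique reducible one. The points $\mf{a}_i$ are boundary-stable for $i\geq0$ and boundary-unstable for $i<0$.

Let $W^*$ be $W$ with a cylindrical end attached. Let $\gr(W;\mf{a})$ be the index of the moduli space $M(W^*;\mf{a})$ of solutions asymptotic to $\mf{a}$ \cite[Section 24.4]{KM}. Since $W$ is a rational homology ball, this index is determined by the absolute rational grading of $\mf{a}$ \cite[Section 28.3]{KM}. It therefore depends neither on $W$ nor on the extension of the spin$^c$ structure.

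\begin{lem}\label{lem:parity}
There is an integer $m(Y)$ such that $\gr(W;\mf{a})\leq m(Y)$ whenever $\gr(W;\mf{a})$ is odd.
\end{lem}

\begin{proof}
Suppose first that $\mf{a}$ is boundary-unstable. Then $M(W^*;\mf{a})$ contains only reducibles \cite[Section 24.4]{KM}, and its index is that of the reducible problem. This is the sum of two terms. The connection contributes $b_1(W)-b^+(W)=0$. The spinor, taken up to complex scale, contributes the real index of a complex linear Dirac operator, minus two. Hence $\gr(W;\mf{a})$ is even.

For the boundary-stable points, we have $\gr(W;\mf{a}_i)=\gr(W;\mf{a}_0)-2i$, which is bounded above. Only the finitely many irreducible points remain.
\end{proof}

\subsection{The chamber}\label{subsec:chamber}

Let $Z$ be the closure of $X\setminus W$. Then $b_1(Z)=0$ and $b^+(Z)=2$. The diffeomorphism $f$ is the identity on a collar of $Y$ in $W$. Since $H^1(Z;\Z)=0$, we can lift $f$ to the spin$^c$ structure so that the lift is the identity on $Z$ and on this collar.

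Choose a path of metrics $g_t$ on $W$ from $g_0$ to $f_*g_0$, equal to a fixed product metric on the collar. Choose a fixed metric on $Z$ which is a product near the boundary. We obtain a family of metrics, parametrized by the circle, on the mapping torus of
\[
X_T=W\cup([0,T]\times Y)\cup Z.
\]
Following \cite[Sections 24.1 and 26.1]{KM}, we perturb the equations by $\mf{q}$ along the neck. We cut this perturbation off in short collars on the two sides, and we add further tame perturbations $\mf{p}_W(t)$ and $\mf{p}_Z$ in those collars, taken from the unit ball of the Banach space of perturbations. Call all of these the \emph{abstract terms}. At a reducible configuration, their $L^2$ norms on the slices $\{\tau\}\times Y$ are uniformly bounded \cite[Definition 10.5.1]{KM}.

We also use a two-form. Let $Z^*$ be $Z$ with a cylindrical end, and let $h$ be a non-zero self-dual $L^2$ harmonic form on $Z^*$; it exists because $b^+(Z)>0$ \cite{APS}. Choose a self-dual form $\omega$, supported in $Z$ away from its collar, with $\langle\omega,h\rangle_{L^2}=1$. We take $\eta=\rho\omega$ for a constant $\rho$.

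\begin{lem}\label{lem:chamber}
There is a constant $\rho$, independent of $\mf{p}_W$ and $\mf{p}_Z$, such that the following hold for all large $T$.
\begin{enumerate}
\item There are no reducible solutions on $X_T$ for any $t$, even if the abstract terms are multiplied by a number in $[0,1]$.
\item The path $(g_t,\rho\omega)$ on $X_T$ has $\deg_c=0$.
\end{enumerate}
\end{lem}

\begin{proof}
On the end of $Z^*$, we have $h=d\zeta$, where $h$ and $\zeta$ decay exponentially. Cut off $\zeta$ on the unit segment of the neck next to $W$. This gives a closed form $h_T$ on $X_T$, which equals $h$ on $Z$ and vanishes on $W$. Its cohomology class $u$ does not depend on $T$, and $u^2=\|h\|^2>0$. Its anti-self-dual part satisfies $\|h_T^-\|\leq Ce^{-\epsilon T}$ for some $\epsilon>0$. Here norms are $L^2$ norms, and constants are independent of $t$, $T$ and $\rho$.

Let $F$ be a closed form representing $c$, and suppose that
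\[
F^+=\rho\omega+\xi+w,
\]
where $w$ is self-dual and harmonic, and $\xi$ is supported on the neck and the collars and obeys the slicewise bound satisfied by the abstract terms. Then
\[
c\cdot u=\int F\wedge h_T=\rho+\langle\xi,h_T\rangle+[w]\cdot u-\langle F^-,h_T^-\rangle.
\]
By the exponential decay of $h$, we have $|\langle\xi,h_T\rangle|\leq C_0$ for a constant $C_0$.

The real class $c$ has a representative supported in $Z$, so the harmonic part of $F^+$ has bounded norm. The form $w$ is the harmonic part of $F^+-\rho\omega-\xi$, and $\|\xi\|\leq C(1+\sqrt T)$. It follows that $\|F^+\|\leq C(1+\rho+\sqrt T)$. Since $\|F^-\|^2=\|F^+\|^2-c^2$, a bound of the same form holds for $\|F^-\|$. For fixed $\rho$, the term $\langle F^-,h_T^-\rangle$ therefore tends to zero as $T\to\infty$.

Fix $\rho>|c\cdot u|+C_0+1$. For large $T$, we conclude that $[w]\cdot u<0$. A reducible solution would give such a form $F$ with $w=0$, which proves (1).

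For (2), take $\xi=0$. By Hodge theory, there is such a form $F$ with $[w]=w(g_t,\rho\omega)$. Thus $w(g_t,\rho\omega)\cdot u<0$ for all $t$. The projection of this loop to a positive plane containing $u$ stays in an open half-plane, and so its degree is zero.
\end{proof}

Fix such a $\rho$. Scaling the abstract terms down to zero gives a compact cobordism with no reducibles. Therefore, for large $T$, the perturbed family of equations on $X_T$ computes $\SW(f,c)$.

\subsection{The point class}\label{subsec:point}

By \cite[Section 24.4]{KM}, we may choose $\mf{p}_Z$ so that all the moduli spaces $M(\mf{b};Z^*)$ are regular. We may also choose $\mf{p}_W(t)$ so that all the moduli spaces $M(W^*;\mf{a})_{S^1}$, parametrized by the base of the mapping torus, are regular. Each of $W$ and $Z$ has connected boundary, so none of these moduli spaces is boundary-obstructed. When non-empty, they are manifolds, possibly with boundary, of dimensions $\gr(\mf{b};Z)$ and $\gr(W;\mf{a})+1$ respectively.

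We will represent the whole of $U^k$ inside $W$. Choose a closed ball $D$ in the collar of $W$ on which $f$ is the identity, away from the support of the abstract terms. A solution in the blow-up includes a non-zero spinor, up to positive scale. By unique continuation, its restriction to $D$ is non-zero. Putting the connection in Coulomb--Neumann gauge on $D$ determines this restriction up to a complex scalar. Thus on each of the parametrized moduli spaces, for $W^*$ or for $X_T$, we get a map
\[
\pi\colon M\longrightarrow\mathbb{P}\bigl(L^2(D;S^+)\bigr).
\]
On the moduli space for $X_T$, the hyperplane class pulls back to $\pm U$.

There are countably many critical points. By Sard's theorem, we can therefore choose a closed projective subspace $V$ of complex codimension $k$ such that
\begin{equation}\label{eq:miss}
\pi\bigl(M(W^*;\mf{a})_{S^1}\bigr)\cap V=\varnothing\qquad\text{whenever }\gr(W;\mf{a})+1<2k.
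\end{equation}

\subsection{The vanishing theorem}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Let $m(Y)$ be as in Lemma~\ref{lem:parity}, and suppose that $\SW(f,c)\neq0$. For every large $T$, there is a solution on $X_T$, for some value of $t$, which $\pi$ maps into $V$. Otherwise, by compactness, the moduli space for a nearby regular perturbation would also miss $V$, and $U^k$ would vanish on it.

Now let $T\to\infty$, passing to a subsequence along which $t$ converges. We apply the compactness theorem for a stretching neck \cite[Sections 24.6, 26.1 and 27.4]{KM}. A further subsequence converges, in the blown-up topology, to a broken solution. This consists of an element of $M(W^*;\mf{a})_{S^1}$, a possibly empty chain of trajectories on $\R\times Y$ from $\mf{a}$ to a critical point $\mf{b}$, and an element of $M(\mf{b};Z^*)$. By additivity of the index,
\[
2k-1=\gr(W;\mf{a})+\gr(\mf{a},\mf{b})+\gr(\mf{b};Z).
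\]
The last term is non-negative, because the data on $Z$ are regular and do not depend on $t$. The middle term is also non-negative: a non-constant trajectory has index at least one, or at least zero if it is boundary-obstructed \cite[Section 14.5]{KM}. Hence $\gr(W;\mf{a})\leq2k-1$.

On the other hand, the restrictions to $D$ converge and $V$ is closed. So $\pi$ maps the limiting element of $M(W^*;\mf{a})_{S^1}$ into $V$, and \eqref{eq:miss} gives $\gr(W;\mf{a})\geq2k-1$. Therefore $\gr(W;\mf{a})=2k-1$. This number is odd, so Lemma~\ref{lem:parity} shows that $2k-1\leq m(Y)$.
\end{proof}

\section{Corks}\label{sec:corks}

Let us first record which dimensions occur in Theorem~\ref{thm:main}. Write $X_n=\CP\#(n-1)\CPb\#(S^2\times S^2)$. Let $\ell$ be the class of a line, let $E_1,\ldots,E_{n-1}$ be the exceptional classes, and let $\sigma_1,\sigma_2$ be the classes of the two factors of $S^2\times S^2$. The class
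\[
c_k=3\ell-E_1-\cdots-E_{n-1}+2\sigma_1+2k\sigma_2
\]
is characteristic, and $c_k^2=10-n+8k$. Thus Theorem~\ref{thm:main} produces a non-zero invariant in dimension $2k$ whenever $n\geq8k+11$. The first case that violates simple type is the class $c_1$, of square $-1$, on $2\CP\#19\CPb$.

\begin{proof}[Proof of Theorem~\ref{thm:cork}]
Choose $k\geq0$ such that $2k-1>m(Y)$ for both orientations of every $Y\in\mc{Y}$, and let $n\geq8k+11$. Let $\mc{C}$ be the set of characteristic classes of square $10-n+8k$. This square is negative. The set $\mc{C}$ contains $c_k$, and it is infinite by Lemma~\ref{lem:flat}(3). By Lemmas~\ref{lem:hom} and~\ref{lem:support}, we have a homomorphism
\[
\Theta\colon\mc{T}_n\longrightarrow\bigoplus_{c\in\mc{C}}\Z,\qquad\Theta(f)=\bigl(\SW(f,c)\bigr)_{c\in\mc{C}}.
\]
By Theorem~\ref{thm:vanish}, it vanishes on $\mc{N}_n$.

For each $c\in\mc{C}$, Theorem~\ref{thm:main} gives a diffeomorphism which has a cork and whose image under $\Theta$ has coordinate $\pm1$ at $c$. Any one of these is exotic and lies outside $\mc{N}_n$. Together they show that the image of $\Theta$ is not contained in a finite sum of coordinates. The image is therefore a subgroup of a free abelian group which is not finitely generated, so it is free abelian of infinite rank.

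Finally, suppose that $C$ were a universal cork. Taking $\mc{Y}=\{\partial C\}$, every diffeomorphism of $X_n$ that has a cork would lie in $\mc{N}_n$. We have just seen that this fails for large $n$.
\end{proof}

\end{document}
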